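\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\core}{core}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
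\newcommand{\defeq}{\coloneqq}

\title{Expansion in finite groups with a semisimple normal subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d(G)$ be the minimal number of generators of a finite group $G$, and let
$e(G)$ be the minimal number of generators with normalized spectral gap at least
$1/2$. We prove that $e(G)\le C\,(d(G)+e(G/N))$ whenever $N\lhd G$ is a direct
product of nonabelian simple groups. The constant $C$ is absolute, and the bound
is optimal for every $G$ up to this constant. Nothing is assumed about the simple
factors, their number, the action of $G$ on them, or the splitting of the
extension. It follows that groups of bounded length without abelian composition
factors form an expanding family if and only if they are boundedly generated.
It also follows that the Cartesian product of all nonabelian finite simple groups
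has a finite subset with a spectral gap.
\end{abstract}

\tableofcontents

\section{Introduction}

Which families of finite groups have expander Cayley graphs of bounded degree?
For a finite group $G$, denote by $d(G)$ the minimal number of generators, and by
$e(G)$ the least size of a multiset in $G$ whose normalized spectral gap,
defined in \eqref{eq:gap}, is at least $1/2$. We set $d(1)=e(1)=1$. A family is
\textbf{boundedly generated} if $d$ is bounded on it, and \textbf{expanding} if
$e$ is bounded on it. By Lemma~\ref{lem:boost}, the value $1/2$ is immaterial.

Always $e(G)\ge d(G)$. Lubotzky and Weiss~\cite{LW} found a second obstruction to
expansion: large abelian quotients of subgroups of small index. In the other
direction, the nonabelian finite simple groups are an expanding
family~\cite{Kas,KLN,BGT}. Sabatini~\cite[Question~1.1]{Sab} asked whether bounded
generation suffices for groups without abelian composition factors; see
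also~\cite{Jez}. Lubotzky and Shomroni~\cite{LS} recently treated the first test
case, direct powers of one simple group of Lie type.

In this paper a \textbf{simple} group is always finite and nonabelian, and a
\textbf{semisimple} group is a finite direct product of simple groups. The
\textbf{length} of a finite group is the least length of a series of normal
subgroups in which every factor is abelian or semisimple.

\begin{theorem}\label{thm:length}
A family of finite groups of bounded length without abelian composition factors
is expanding if and only if it is boundedly generated. More precisely, there is
an absolute constant $C$ such that $e(G)\le C^\ell d(G)$ for every such group $G$
of length $\ell$.
\end{theorem}

Some bound on the length is needed, by Remark~\ref{rem:length}.
Theorem~\ref{thm:length} comes from a statement about all finite groups: a
semisimple normal subgroup obstructs expansion only through the number of
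generators. Recall that the \textbf{layer} of $G$ is the product of its
subnormal quasisimple subgroups.

\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $C$ such that, for every finite group $G$ and every
semisimple normal subgroup $N$ of $G$,
\[
 \max\{d(G),e(G/N)\}\le e(G)\le C\bigl(d(G)+e(G/N)\bigr).
\]
The same holds when $N$ is the layer of $G$.
\end{theorem}

For example, $e(T\wr Q)=O(e(Q))$ uniformly over all simple groups $T$ and all
transitive permutation groups $Q$. The case $G=N$ has the following consequence.
A finite subset of a compact group $K$ \textbf{has a spectral gap} if it has no
almost invariant unit vectors among the functions of mean zero in $L^2(K)$.

\begin{corollary}\label{cor:profinite}
A countable Cartesian product of simple groups has a finite subset with a
spectral gap if and only if it is topologically finitely generated. In
particular, the product of all simple groups, one from each isomorphism class,
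has such a subset.
\end{corollary}

By~\cite{Ros}, the Haar integral is therefore the only invariant mean on
$L^\infty(K)$ for every finitely generated product $K$ of simple groups.

In bounded length, the main theorem reduces the opening question to one about
representations induced from linear characters. Call an irreducible
representation \textbf{of abelian type} if its image has an abelian normal
subgroup whose isotypic components are one-dimensional.

\begin{corollary}\label{cor:criterion}
A family of finite groups of bounded length is expanding if and only if it is
boundedly generated and its members have multisets of bounded size with a uniform
spectral gap in all nontrivial irreducible representations of abelian type.
\end{corollary}

The closest earlier results concern direct products. In the following table $T$
is simple and $d=d(G)$.
\begin{center}\small
\begin{tabular}{@{}p{0.43\textwidth}|p{0.32\textwidth}|p{0.17\textwidth}@{}}
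 $G$ & bound & source\\ \hline
 $T^m$, with $T$ not alternating or Suzuki
   & $O(d)$ elements with gap $\Omega(d^{-\log_23})$ & \cite{LS}\\
 $\SL_n(\F_p)^m$, with $n\ge3$ and $p\ge5$ & $e(G)\le C(n,p)\,d$
   & Salehi Golsefidy and Li, see \cite{LS}\\
 $\Alt(n)^m$, with $\log m\approx(\log n)^a$, for infinitely many $n$
   & $e(G)\le C(a)$ & \cite{BK}\\
 at most $r$ nonisomorphic simple factors of Lie type and rank at most $r$
   & $e(G)\le C(r)$ & \cite[Section~8]{BGGT}\\
 every semisimple group & $e(G)\le Cd$ & Theorem~\ref{thm:main}
\end{tabular}
\end{center}
The analogue of the first row for Suzuki groups is announced in~\cite{LS}. The
special case $G=N=T^m$ of Theorem~\ref{thm:main} is conjectured there, and for
alternating $T$ it contains \cite[Question~1.12]{Jez}. For us this case is a
preliminary step. The main difficulties are the unbounded number of isomorphism
types and the action of $G$ on the factors. Semidirect products with abelian
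kernel were studied by Alon, Lubotzky and Wigderson~\cite{ALW}. Rozenman, Shalev
and Wigderson~\cite{RSW} treated iterated wreath products of a large alternating
group in its natural action. Their groups have unbounded length, so
Theorem~\ref{thm:length} does not contain their result.

\begin{question}
Can $C^\ell$ in Theorem~\ref{thm:length} be replaced by $C\ell$?
\end{question}

\subsection{Proof overview}

Let $\Omega$ be the set of simple factors of $N$. A function $\phi$ on $\Omega$
determines a subgroup $N[\phi]$, in which isomorphic factors with equal values of
$\phi$ are identified diagonally. Our generators are lifts of expanding generators
of $G/N$, together with expanding generators of one subgroup $N[\phi]$.

\paragraph{Linearization.}
Theorem~\ref{thm:linear} shows that a vector is almost fixed by $N[\phi]$ as soon as
it is almost fixed by the full diagonal and by a certain elementary abelian
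$2$-group. The loss is an absolute constant. This strengthens the amplification
theorem of~\cite{LS}, up to constants, and it lets us use linear codes inside $N$.
As in~\cite{EJ,LS}, the proof estimates angles between fixed subspaces. The
induction with summable losses is modelled on the analysis of Kac's walk
in~\cite{CCL}.

\paragraph{Sampling.}
Theorem~\ref{thm:sampling} shows that if high powers of groups $N_i$ expand, then so
does $\prod_iN_i$, provided that few of the $N_i$ are small. We choose one
coordinate of each power at random. H\"older's inequality bounds the moments of
the resulting random walk by those of the given walks.

\paragraph{The action on the factors.}
We need a function $\phi$ with few values such that the subgroups
$N[\phi\circ g]$, for $g\in G$, together expand $N$. We construct one for many copies
of a single orbit, and combine different orbits by sampling. There can be
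$n^{\Omega(dn)}$ orbits of size $n$, which is too many for sampling. In
Section~\ref{sec:levels} we therefore divide the subgroups of $G$ into levels, each
of exponential growth, and different levels are separated by the action itself.

\paragraph{The extension.}
The subgroups $N[\phi\circ g]$ need not be conjugate in $G$, and $G$ need not split
over $N$. However, the centralizer of a suitable involution maps onto $G/N$ and
normalizes a permutation module $\F_2^\Omega\le N$. We transport almost invariance
inside this module by its spectral measure, as is usual for relative property~(T)
(see~\cite{Sha}), and return to $N$ by linearization.

\section{Preliminaries}

We write $X\ll Y$ if $X\le CY$ for an absolute constant $C$. The letters $C$ and $c$
denote positive absolute constants, which may change between occurrences. Averages
$\E$ over finite sets are uniform, and $[n]=\{1,\ldots,n\}$. We use the
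classification of finite simple groups, including its consequences that simple
groups are $2$-generated and that there are at most two of each order.

Let $v$ be a vector in a finite-dimensional unitary representation of a finite
group $G$. For $H\le G$, let $P_H$ be the orthogonal projection onto the $H$-fixed
vectors. For a nonempty multiset $S$ in $G$, denote
\begin{equation}\label{eq:gap}
 \delta(H)\defeq\|v-P_Hv\|,\qquad
 \En_S(v)\defeq\tfrac12\E_{s\in S}\|sv-v\|^2,\qquad
 \gap_G(S)\defeq\inf\frac{\En_S(v)}{\delta(G)^2}.
\end{equation}
The infimum is over all representations and all $v$ with $\delta(G)\ne0$. It is the
usual normalized gap of the Cayley graph of $S\uplus S^{-1}$. It does not decrease
in quotients, so $e(G/N)\le e(G)$. The quantity $\delta(H)$ is increasing in $H$, and
\begin{equation}\label{eq:delta}
 \En_H(v)=\delta(H)^2,\qquad \delta(H)\le\max_{h\in H}\|hv-v\|\le2\delta(H).
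\end{equation}
Inequalities involving $\delta$ are asserted for all representations and all
vectors. As $\delta(H)^2$ and $\En_S(v)$ are additive over orthogonal sums of
representations, a linear inequality between them can be checked in the nontrivial
irreducible representations.

\begin{lemma}\label{lem:boost}
If $\gap_G(S)\ge\eps>0$, then $e(G)\le C(\eps)|S|$.
\end{lemma}

\begin{proof}
This is derandomized squaring~\cite{RV}. Add the inverses and $2|S|$ copies of the
identity. The averaging operator then has norm $\lambda\le1-\eps/2$ on the nontrivial
irreducible representations. Take a regular multigraph of absolutely bounded degree
on the vertex set $S$, with nontrivial normalized eigenvalues in $[-0.1,0.1]$.
Replace $S$ by the multiset of products $s^{-1}t$ over its directed edges $(s,t)$. The
normalized adjacency matrix is $0.9$ times the projection onto the constants plus a
matrix of norm at most $0.1$, so the new norm is at most $0.9\lambda^2+0.1$. While
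$\lambda\ge1/2$, this step multiplies $1-\lambda$ by at least $1.35$.
\end{proof}

\begin{observation}\label{obs:union}
Let $H_1,\ldots,H_k\le G$ satisfy $e(H_i)\le s$ and $\delta(G)^2\ll\E_i\delta(H_i)^2$.
Then $e(G)\ll ks$. Indeed, repeat an optimal multiset of each $H_i$ until its size
lies in $[s,2s]$. The union $S$ satisfies $\En_S(v)\ge\frac14\E_i\delta(H_i)^2$, and
Lemma~\ref{lem:boost} applies.
\end{observation}

Fix a small absolute constant $c_0>0$. An involution $u$ of a simple group is
\textbf{admissible} if $|\chi(u)|\le(1-c_0)\chi(1)$ for every nontrivial irreducible
character $\chi$.

\begin{fact}\label{fact:involution}
For a suitable $c_0$, the following hold.
\begin{enumerate}
\item[(a)] Every involution of a simple group that is not alternating is
admissible. So is every involution of $\Alt(n)$ moving at least $n/3$ points.
\item[(b)] Every simple group $T$ has an admissible involution whose conjugacy class
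is invariant under $\Aut(T)$.
\end{enumerate}
\end{fact}

For groups of Lie type, (a) is Gluck's uniform bound on character
ratios~\cite{Gluck}. For alternating groups it follows from Roichman's
theorem~\cite{Roi}, which for large $n$ bounds the ratio of a nonlinear irreducible
character of $\Sym(n)$, at an element moving $k$ points, by $(1-1/n)^{ck}$. Finitely
many groups only affect $c_0$. By \cite[Lemma~12.1]{FGS}, every simple group has an
$\Aut(T)$-invariant class of involutions. In $\Alt(n)$ we take the involutions of
maximal support. This gives (b).

Let $F$ be a finite $\F_2$-vector space and let $J$ be a nonempty finite set. We call
a subspace $M\le F^J$ a \textbf{code} if each nonzero element has at least $|J|/10$
nonzero coordinates.

\begin{fact}[Gilbert--Varshamov]\label{fact:code}
There is a code $M\le F^J$ with $|M|\ge|F|^{|J|/2}$. Indeed, for $F=\F_2$ the Hamming
balls of radius $|J|/10$ around a maximal code cover $\F_2^J$, and each has at most
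$2^{|J|/2}$ points. In general, tensor this code with $F$.
\end{fact}

\section{Linearization}\label{sec:linear}

Let $\Omega$ be a finite set in which every point $x$ has a \textbf{type} $T_x$, a
simple group. Isomorphic types are taken to be equal. Denote
$N_Y\defeq\prod_{x\in Y}T_x$ for $Y\subseteq\Omega$, and $N\defeq N_\Omega$. A
\textbf{labeling} is any function $\phi$ on $\Omega$, and
\[
 N_Y[\phi]\defeq\{f\in N_Y: f_x=f_y\text{ whenever }T_x=T_y\text{ and }\phi(x)=\phi(y)\}.
\]
We abbreviate $\delta(N[\phi])$ to $\delta(\phi)$, and write $N[\phi,\psi]$ and
$\delta(\phi,\psi)$ for the labeling $x\mapsto(\phi(x),\psi(x))$. A constant labeling
gives the \textbf{diagonal} $\Delta$, which has one factor of each type and lies in
every $N[\phi]$.

Choose an admissible involution $u_T$ of each type $T$. For $a\in\F_2^\Omega$ and a
subspace $W\le\F_2^\Omega$, denote $u^a\defeq(u_{T_x}^{a(x)})_{x\in\Omega}$ and
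$u^W\defeq\{u^a:a\in W\}$. We say that $W$ \textbf{defines} $\phi$ if $\phi(x)=\phi(y)$
exactly when $a(x)=a(y)$ for all $a\in W$. For example, the space $W(\phi)$ of all
functions that factor through $\phi$ defines $\phi$, and $u^{W(\phi)}\le N[\phi]$.

\begin{theorem}[Linearization]\label{thm:linear}
If $W$ defines $\phi$, then $\delta(\phi)\ll\delta(\Delta)+\delta(u^W)$.
\end{theorem}

\begin{proof}
We may assume $W\ne0$. Each $x\in\Omega$ gives a point $\hat x$ of the dual space
$W^*$, by evaluation. The homomorphism
$\Delta^{W^*}\to N$, $f\mapsto(f(\hat x)_{T_x})_x$, has image $N[\phi]$. It maps the
constant functions onto $\Delta$, and it maps $y\mapsto u^{y(a)}$ to $u^a$, where
$u=(u_T)_T\in\Delta$. We may therefore work in $\Delta^{W^*}$.

For $U\le W$, let $D_U\cong\Delta^{U^*}$ be the subgroup of functions that factor
through $W^*\to U^*$. Denote $\rho_j\defeq\E_{\dim U=j}\,\delta(D_U)^2$. We have to
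bound $\rho_{\dim W}$.

\emph{Step 1: $\rho_1\ll\delta(\Delta)^2+\delta(u^W)^2$.}
If $U=\{0,a\}$, then $D_U\cong\Delta^2$ and $u^a=(1,u)$. Consider a nontrivial
irreducible representation $V_0\otimes V_1$ of $\Delta^2$, and let $P=P_\Delta$. Either
$P=0$, or $V_1\cong V_0^*$ and $Pu^aP=(\chi(u)/\chi(1))P$, where $\chi$ is the
nontrivial character of $V_1$. By admissibility,
\[
 c_0\|Pv\|\le\|P(u^a-1)Pv\|\le\|u^av-v\|+2\|v-Pv\|.
\]
Hence $\delta(D_U)^2\ll\delta(\Delta)^2+\|u^av-v\|^2$ in every representation.

\emph{Step 2: $\rho_{j-1}\ge\bigl(1-2/(2^j-1)\bigr)\rho_j$ for $j\ge2$.}
Let $\dim U=j$. The hyperplanes of $U$ are the kernels of the $2^j-1$ nonzero
$b\in U^*$, and $D_{\ker b}$ consists of the functions on $U^*$ invariant under
translation by $b$. Let $P_b$ be the projection onto its fixed vectors. It suffices
to prove $\|\sum_bP_b\|\le2$ in every nontrivial irreducible representation
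$\bigotimes_{y\in U^*}V_y$ of $D_U$.

Let $Y$ be the set of $y$ with $V_y$ nontrivial, and let $t=|Y|$. For $y\in Y$ we have
$\dim V_y\ge3$, as $\Delta$ is semisimple. Now $P_b\ne0$ only if $V_{y+b}\cong V_y^*$
for all $y$. This forces $Y+b=Y$, so it holds for at most $t-1$ values of $b$. For
such $b$, the image of $P_b$ is spanned by one unit vector $w_b$. It is the tensor
product, over the pairs $\{y,y+b\}$, of the vectors
$(\dim V_y)^{-1/2}\sum_ie_i\otimes e_i^*$, where $(e_i)$ is an orthonormal basis of
$V_y$.

If $b\ne b'$ are two such values, then $Y$ is a union of $t/4$ cosets of
$\langle b,b'\rangle$. On the coset of $y$ the two pairings form one $4$-cycle, so this
coset contributes the factor $\dim V_y/(\dim V_y)^2\le1/3$ to
$|\langle w_b,w_{b'}\rangle|$. The norm of $\sum_bP_b$ is the norm of the Gram matrix of
the $w_b$. It is therefore at most $\max\{1,1+(t-2)3^{-t/4}\}\le2$.

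The theorem follows, because $\prod_{j\ge2}\bigl(1-2/(2^j-1)\bigr)>0$.
\end{proof}

For a single type, the next corollary is a form of the amplification theorem
of~\cite{LS}.

\begin{corollary}\label{cor:join}
For all labelings, $\delta(\phi,\psi)\ll\delta(\phi)+\delta(\psi)$. Indeed,
$W=W(\phi)+W(\psi)$ defines $(\phi,\psi)$, and
$\delta(u^W)\le2\delta(\phi)+2\delta(\psi)$ by \eqref{eq:delta}.
\end{corollary}

\begin{corollary}\label{cor:code}
Let $M\le F^J$ be a code, and let $\psi\colon\Omega\to M$ be a labeling with
coordinates $\psi_j$. Then $\delta(\psi)^2\ll\E_{j\in J}\,\delta(\psi_j)^2$.
\end{corollary}

\begin{proof}
The space $W=\{\lambda\circ\psi:\lambda\in M^*\}$ defines $\psi$. Let $M^*$ act through
$\lambda\mapsto u^{\lambda\circ\psi}$. Its characters are the elements $m\in M$. The
character $m$ is trivial on the subgroup of functionals that factor through
coordinate $j$ exactly when $m_j=0$, and this subgroup maps into $N[\psi_j]$.
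Decomposing $v$ by characters gives $\delta(u^W)^2\le10\,\E_j\delta(\psi_j)^2$. Now
apply Theorem~\ref{thm:linear}.
\end{proof}

\section{Sampling}

Let $\Gamma$ be the free group on a finite set $J$. The \textbf{gap} of a homomorphism
$\theta\colon\Gamma\to H$ is the gap in $H$ of the multiset $\theta(J)$.

\begin{theorem}[Sampling]\label{thm:sampling}
Let $(N_i)_{i\in I}$ be finitely many finite groups, and let $z_i\ge\max\{60,|N_i|\}$
satisfy $\sum_i1/z_i\le1$. For each $i$, let $M_i$ be a finite set with
$|M_i|\ge z_i^{52}$, and let $(\theta_{i,y})_{y\in M_i}\colon\Gamma\to N_i^{M_i}$ have
gap at least $\eps\in(0,1]$. Then there are $y_i\in M_i$ such that
$(\theta_{i,y_i})_{i\in I}\colon\Gamma\to\prod_iN_i$ has gap at least $\eps/15$.
\end{theorem}

\begin{proof}
Choose the $y_i$ independently and uniformly, and let $\theta=(\theta_{i,y_i})_i$.
Denote
\[
 L\defeq\frac12+\frac1{4|J|}\sum_{j\in J}(j+j^{-1}).
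\]
In every unitary representation $0\le L\le1$ and
$\langle(1-L)v,v\rangle=\frac12\En_J(v)$.

Fix a nonempty $I_0\subseteq I$ and $\pi=\bigotimes_{i\in I_0}\pi_i$, where $\pi_i$ is a
nontrivial irreducible representation of $N_i$ with character $\chi_i$. Denote
$Z\defeq\sum_{i\in I_0}\ln z_i>4$ and $k\defeq\lceil24Z/\eps\rceil$. Let $w\in\Gamma$ be
random with law $L^k$. By the independence of the $y_i$,
\begin{equation}\label{eq:trace}
 \frac{\E\tr\pi(\theta(L))^k}{\dim\pi}=\E_w\prod_{i\in I_0}f_i(w),
 \qquad
 f_i(w)\defeq\E_{y\in M_i}\frac{\chi_i(\theta_{i,y}(w))}{\chi_i(1)}.
\end{equation}

\emph{Step 1: moments of $f_i$.}
The function $f_i$ is the normalized character of the representation $\sigma$ of
$N_i^{M_i}$ that is the sum of the copies of $\pi_i$ on the coordinates. For an integer
$p\ge1$, the function $|f_i|^{2p}$ is the normalized character of
$(\sigma\otimes\sigma^*)^{\otimes p}$. This representation is a sum of pieces of equal
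dimension indexed by $M_i^{2p}$, and a piece has no fixed vector if some entry of its
index occurs only once. At most $|M_i|^pp^{2p}$ indices have all entries repeated. On
the complement of the fixed vectors, $L\le1-\eps/2$. Hence
\begin{equation}\label{eq:moment}
 \E_w|f_i(w)|^{2p}\le e^{-12Z}+(p^2/|M_i|)^p.
\end{equation}

\emph{Step 2: H\"older's inequality.}
Let $I_1\defeq\{i\in I_0:z_i\ge\sqrt Z\}$ and $Z_1\defeq\sum_{i\in I_1}\ln z_i$. As
$\sum_i1/z_i\le1$, the set $I_0\setminus I_1$ has at most $\sqrt Z$ elements, and each
satisfies $\ln z_i\le\sqrt Z/2$. So $Z_1\ge Z/2$. For $i\in I_1$, take
$p_i\defeq\lceil Z_1/(2\ln z_i)\rceil$. Then
\[
 \frac{Z_1}{\ln z_i}\le2p_i\le\frac{3Z_1}{\ln z_i},\qquad
 p_i\le z_i^2,\qquad
 \beta\defeq\sum_{i\in I_1}\frac1{2p_i}\in[\tfrac13,1].
\]
In particular $(p_i^2/|M_i|)^{p_i}\le z_i^{-48p_i}\le e^{-12Z}$. We use $|f_i|\le1$ for
$i\notin I_1$, and H\"older's inequality and \eqref{eq:moment} for the other factors.
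This bounds \eqref{eq:trace} by $(2e^{-12Z})^\beta\le2e^{-4Z}$.

\emph{Step 3: the union bound.}
By Markov's inequality, $\|\pi(\theta(L))\|^k\ge e^{-Z}$ has probability at most
$2e^{-3Z}\dim\pi$. The dimensions of the $\pi$ with a given $I_0$ sum to at most
$\prod_{i\in I_0}|N_i|\le e^Z$. So the total probability of these events is at most
\[
 2\sum_{I_0\ne\emptyset}\prod_{i\in I_0}z_i^{-2}\le2(e^{1/60}-1)<1.
\]
Outside them, $\|\pi(\theta(L))\|\le e^{-Z/k}\le e^{-\eps/25}$ for every nontrivial
irreducible $\pi$. The gap is then at least $2(1-e^{-\eps/25})\ge\eps/15$.
\end{proof}

\section{Semisimple groups}

\begin{proposition}\label{prop:power}
If $T$ is simple and $m\le|T|^{208}$, then $e(T^m)\ll1$.
\end{proposition}

\begin{proof}
Corollary~\ref{cor:join}, for the two projections of $[m]^2$, and
Observation~\ref{obs:union} give $e(T^{m^2})\ll e(T^m)$. So it suffices to find one
$m\ge|T|^c$ with $e(T^m)\ll1$, and we may assume that $T$ is large. By
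\cite[Theorem~1.1]{LS}, we have $e(T^{|T|})\ll1$ unless $T$ is an alternating or a
Suzuki group. We treat these two families.

\medskip\noindent\emph{Alternating groups.}
Let $T=\Alt(n)$. Choose $r=\lfloor n/4\rfloor$ disjoint blocks of four points, and let
$\Sym(r)\le T$ permute them rigidly. Let $z_1,\ldots,z_r$ be the copies of one double
transposition in the blocks. Let $h=\lfloor r/4\rfloor$ and $J=[2h]$, and let $F$ be an
$\F_2$-space with $r^{1/4}\le|F|\le2r^{1/4}$. Take a code in $F^h$ from
Fact~\ref{fact:code} and pad it with zeros to a subspace $M\le F^J$. Then
$|M|\ge2|T|^c$.

Fix $\kappa\colon[r]\to F$ with all fibers of size at least $\lfloor r/|F|\rfloor$. For
fixed $m\in M$ and uniform $m^0\in F^J$, the number of occurrences of a given symbol in
$m+m^0$ is binomial, with mean at most $r/(2|F|)$. By Chebyshev's inequality, with
probability $1-O(|F|^2/r)$ no symbol occurs more than $\lfloor r/|F|\rfloor$ times. So
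there are $m^0$, a set $\Omega\subseteq M$ with $|\Omega|\ge|M|/2$, and permutations
$\sigma_m\in\Sym(r)$ such that
\[
 \kappa(\sigma_mj)=m_j+m^0_j\qquad(m\in\Omega,\ j\in J).
\]
Let $\sigma=(\sigma_m)_m\in T^\Omega$ and $\eta=\delta(\Delta)+\|\sigma v-v\|$. We show
that $\delta(T^\Omega)\ll\eta$. This suffices, since $e(\Delta)\ll1$ by~\cite{Kas}.

For $\lambda\in F^*$, conjugating $\prod_iz_i^{\lambda(\kappa(i))}\in\Delta$ by $\sigma$
gives $f=(\prod_{j\le r}z_j^{\lambda(\kappa(\sigma_mj))})_m$. Let $\tau\in\Delta$ be a
product of $3$-cycles, one in each block indexed by $J$. The product of the conjugates
of $f$ by $\tau$ and by $\tau^2$ agrees with $f$ on these blocks and is trivial on the
others. Multiply it by an element of $\Delta$ to remove $m^0$, and conjugate by
$\Sym(J)\le\Delta$. We find that all the elements
\[
 g_{\lambda,\rho}\defeq\Bigl(\prod_{j\in J}z_j^{\lambda(m_{\rho j})}\Bigr)_{m\in\Omega}
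 \qquad(\lambda\in F^*,\ \rho\in\Sym(J))
\]
move $v$ by $O(\eta)$.

They lie in the image of $(M^*)^J$ under $b\mapsto(\prod_jz_j^{b_j(m)})_m$. The diagonal
copy of $M^*$ maps onto $u^W$, where $u=\prod_{j\in J}z_j$ is admissible and
$W=M^*|_\Omega$ separates the points of $\Omega$. A character
$(\xi^j)_j\in M^J$ of $(M^*)^J$ takes the value $(-1)^{\lambda(s(\rho))}$ at the tuple
defining $g_{\lambda,\rho}$, where $s(\rho)=\sum_j(\xi^j)_{\rho j}$.

Suppose that this character is nontrivial on the diagonal. Then $\sum_j\xi^j\ne0$. As
$|J|$ is even, $\zeta=\xi^j+\xi^k\ne0$ for some $j,k$. Exchanging $\rho j$ and $\rho k$
changes $s(\rho)$ by $\zeta_{\rho j}+\zeta_{\rho k}$. This is nonzero with probability
at least $1/20$, because $\zeta$ has at least $|J|/20$ nonzero and $|J|/2$ zero
coordinates. So $s(\rho)\ne0$ with probability at least $1/40$, and the character equals
$-1$ for at least $1/80$ of the pairs $(\lambda,\rho)$. Thus
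$\delta(u^W)^2\ll\E\|g_{\lambda,\rho}v-v\|^2\ll\eta^2$, and Theorem~\ref{thm:linear}
gives $\delta(T^\Omega)\ll\eta$.

\medskip\noindent\emph{Suzuki groups.}
Let $T={}^2B_2(q)$, so $|T|\le q^5$. By~\cite{Suzuki}, nontrivial elements have
centralizers of order at most $q^2$, and nontrivial irreducible characters $\chi$ have
degree at least $(q-1)\sqrt{q/2}$. Hence $|\chi(g)|\le2q^{-1/2}\chi(1)$ for $g\ne1$. We
also need that, for a nontrivial reduced word $w$ and uniform $a,b\in T$,
\begin{equation}\label{eq:word}
 \Pr[w(a,b)=1]\ll|w|\,q^{-1/2}.
\end{equation}
We argue as in~\cite{BGT}. Let $\vartheta=\sqrt{2q}$. The big Bruhat cell omits a
proportion $1/(q^2+1)$ of $T$, and is parametrized bijectively by
$\F_q^4\times\F_q^\times$. The entries of its matrices and of their inverses are Laurent
polynomials over $\F_2$, independent of $q$, in the parameters and their $\vartheta$th
powers. After clearing denominators, each entry of $w(a,b)-1$ has the form
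$p(x,x^\vartheta)$, with $x\in\F_q^{10}$ and $\deg p\ll|w|$. Some $p$ is nonzero, since
for fixed $w$ the probability in \eqref{eq:word} tends to $0$ as
$q\to\infty$~\cite{DPSS}. If $\deg p<\vartheta$, then $p(x,x^\vartheta)$ is a nonzero
polynomial of degree $O(|w|\vartheta)$, and the Schwartz--Zippel lemma gives
\eqref{eq:word}. Otherwise \eqref{eq:word} is trivial.

Let $m=\lfloor q^{1/5}\rfloor$, choose $a,b\in T^m$ uniformly, and let
$A=\frac14(a+a^{-1}+b+b^{-1})$. Let $\pi$ be an irreducible representation of $T^m$ that
is nontrivial on exactly $t\ge1$ factors, and let $k=2\lceil t\ln q\rceil\le q^{1/4}$. By
Kesten's bound, a random word of length $k$ is freely trivial with probability at most
$(\sqrt3/2)^k$. The coordinates of $(a,b)$ are independent, so
\[
 \frac{\E\tr\pi(A)^k}{\dim\pi}\le(\sqrt3/2)^k+(Cq^{-1/4})^t\le2q^{-t/5}.
\]
Let $P$ be the spectral projection of $\pi(A)$ for $[0.99,1]$. The law of $(a,b)$ is
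invariant under conjugation, so $\E P$ is a scalar $\gamma$ by Schur's lemma, and
$\gamma\le2q^{-t/5}\,0.99^{-k}\le q^{-t/10}$.

Take $100$ independent pairs $S_i$, with projections $P_i$. Integrating one projection
at a time,
\[
 \E\tr(P_1\cdots P_{99}P_{100}P_{99}\cdots P_1)=\gamma^{100}\dim\pi\le q^{-10t}\dim\pi.
\]
The sum over all nontrivial $\pi$ is at most $\sum_{t\ge1}(m|T|q^{-10})^t<1/4$. So for
some choice of the pairs, $\|P_1\cdots P_{100}\|<1/2$ in every such $\pi$. Then
$\frac12\|v\|\le\sum_i\|v-P_iv\|\le10\sum_i\En_{S_i}(v)^{1/2}$, and $e(T^m)\ll1$ by
Lemma~\ref{lem:boost}.
\end{proof}

\begin{proposition}\label{prop:semisimple}
Let $D\ge1$ be an integer. If every simple group $T$ occurs at most $|T|^D$ times as a
factor of a semisimple group $N$, then $e(N)\ll D$.
\end{proposition}

\begin{proof}
Suppose first that $D=2$. Apply Theorem~\ref{thm:sampling} to the simple factors of $N$,
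with $z_i=|T|^4$ for a factor of type $T$. Then $\sum_i1/z_i\le2\sum_{n\ge60}n^{-2}<1$.
Proposition~\ref{prop:power} provides the homomorphisms, once its multisets are repeated
to a common bounded size. Hence $e(N)\ll1$.

In general, for each type $T$ in $N$ take an $\F_2$-space with $|T|\le|F_T|\le2|T|$ and
a code $M_T\le F_T^{2D}$ with $|M_T|\ge|T|^D$. Let $\Omega=\bigsqcup_TM_T$, where the
points of $M_T$ have type $T$. Then $N$ is a quotient of $N_\Omega$. Let $\psi$ be the
natural map from $\Omega$ to the code $\bigoplus_TM_T\le(\bigoplus_TF_T)^{2D}$. We have
$N_\Omega[\psi]=N_\Omega$, and $e(N_\Omega[\psi_j])\ll1$ by the case $D=2$. Now use
Corollary~\ref{cor:code} and Observation~\ref{obs:union}.
\end{proof}

\section{Levels of subgroups}\label{sec:levels}

Superexponential subgroup growth is caused by alternating chief factors; see
Jaikin-Zapirain and Pyber~\cite{JP}. We show that it disappears once the largest such
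factor of the coset action is specified. We count along maximal chains, using two
results on primitive groups of degree $r$. Those not containing $\Alt(r)$ have order at
most $4^r$~\cite{PrS}, and there are at most $C^r$ conjugacy classes of primitive
subgroups of $\Sym(r)$~\cite{PyS}.

\begin{observation}\label{obs:alt}
If a permutation group of degree $n$ has $b$ composition factors $\Alt(r)$, with $r\ge7$,
then $rb\le2n$. Indeed, the exponent of $3$ is at least $r/4$ in $|\Alt(r)|$ and at most
$n/2$ in $n!$.
\end{observation}

\begin{observation}\label{obs:commutator}
If the images of finitely many normal subgroups under a homomorphism all contain a
perfect group, then so does the image of their intersection. Indeed, the intersection
contains their iterated commutator.
\end{observation}

\begin{theorem}\label{thm:levels}
Let $G$ be a $d$-generated finite group. One can assign to each subgroup an integer
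$k\ge0$, its \textbf{level}, invariant under conjugation, so that:
\begin{enumerate}
\item[(a)] each level contains at most $C^{dn}$ subgroups of index $n$;
\item[(b)] no subgroup of level $k\ge1$ contains the intersection of all subgroups of
level less than $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the normal subgroups $K$ such that $G/K$ has a unique minimal normal subgroup,
of the form $\Alt(r)^b$ with $r\ge7$. Denote $\nu(K)\defeq rb$, and list these subgroups as
$K_1,K_2,\ldots$ with $\nu$ nondecreasing. The level of $H$ is the largest $k$ with
$\core_G(H)\le K_k$, or $0$ if there is none.

The core of a subgroup of level less than $k$ has nontrivial image in $G/K_k$, so this
image contains the socle. By Observation~\ref{obs:commutator}, the intersection of all
these cores is not contained in $K_k$. This proves (b).

For (a), fix $n$ and $k$, and denote $K=K_k$ if $k\ge1$. For $H$ of index $n$ and level
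$k$, take a maximal chain $G=H_0>\cdots>H_t=H$, and let $n_j=[G:H_j]$. There are at most
$2^n$ sequences $(n_j)$, and $\sum_j\sqrt{nn_j}\le4n$. So it suffices to show that, given
$H_{j-1}$ and $n_j$, at most $C^{d\sqrt{nn_j}}$ subgroups occur as $H_j$.

Denote $L=H_{j-1}$, $r=[L:H_j]$, $B=\core_L(H_j)$ and $R_i=\core_G(H_i)$. The group $L/B$
is primitive of degree $r$, and $d(L)\le dn_{j-1}$.

\emph{Case 1: $r\le6$, or $L/B$ does not contain $\Alt(r)$.}
Then $|L/B|\le4^r$, and there are at most $rC^r4^{rdn_{j-1}}\le C^{dn_j}$ choices for $H_j$.

In the other cases $L/B$ is $\Alt(r)$ or $\Sym(r)$ with $r\ge7$. Then $B$ determines $H_j$
up to $r$ choices, and we count the subgroups $B$.

\emph{Case 2: $R_{j-1}\le B$.}
Then $B/R_{j-1}$ is the centralizer of a chief factor $\Alt(r)$ of
$L/R_{j-1}\le\Sym(n_{j-1})$. By the Jordan--H\"older theorem and
Observation~\ref{obs:alt}, there are at most $n$ choices.

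\emph{Case 3: $R_{j-1}\not\le B$.}
The group $R_{j-1}/R_j$ is a subdirect power of $R_{j-1}B/B$. Its derived subgroup $\Sigma$
is therefore a subdirect power of $\Alt(r)$, so $\Sigma\cong\Alt(r)^b$ for some $b$. The
kernel of $\Sigma\to L/B$ is the product of all simple factors but one, say $\Sigma_1$. The
$G$-conjugates of this kernel intersect trivially, so $G$ permutes the factors
transitively. Moreover $L$ normalizes $\Sigma_1$, and $B=C_L(\Sigma_1)$. In particular
$L_1=N_G(\Sigma_1)$ has index $b\le n_{j-1}$. The subgroup $K'=C_G(\Sigma)$ is on our list
and contains $\core_G(H)$. Hence $k\ge1$ and
\begin{equation}\label{eq:rb}
 rb\le\min\{n_j,\nu(K)\}.
\end{equation}

Suppose that $K\le K'$. Then $K'/K$ is the centralizer of a chief factor $\Alt(r)^b$ of
$G/K$, which is a quotient of a permutation group of degree $n$. There are at most $n$
choices for $K'$, and at most $n$ for the simple factor of the socle of $G/K'$ that
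corresponds to $\Sigma_1$. This leaves at most $n^2$ choices for $B$.

Suppose now that $K\not\le K'$. We claim that
\begin{equation}\label{eq:nu}
 \nu(K)\le2n/r.
\end{equation}
This will finish the proof. Indeed, $B$ is determined by $L_1$, which is a union of cosets
of $L$, and by a homomorphism $L_1\to\Aut(\Sigma_1)\cong\Sym(r)$. There are at most
$2^{n_{j-1}}$ choices for the first and $r^{rdb}$ for the second. By \eqref{eq:rb} and
\eqref{eq:nu},
\[
 rb\ln r\le\sqrt{2nn_j/r}\,\ln r\le2\sqrt{nn_j}.
\]

If $R_{j-1}\le K$, then \eqref{eq:nu} follows from Observation~\ref{obs:alt}, as
$n_{j-1}\le n/r$. So assume $R_{j-1}\not\le K$. Since $K$ does not centralize the minimal
normal subgroup $\Sigma$ of $G/R_j$, we have $\Sigma\le KR_j/R_j$. This has two
consequences. First, the orbits of $K$ on $G/H_j$ have size at least $r$. Second,
$[R_{j-1},R_{j-1}]\le KR_j$, so the image of $R_j$ in $G/K$ contains the socle, which we
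write as $\Alt(r_0)^{b_0}$.

The group $R_j$ preserves each fiber $O$ of $G/H\to G/H_j$. Let $R_O\lhd R_j$ be the kernel
of its action on $O$. Say that $O$ \emph{sees} a simple factor of the socle of $G/K$ if the
factor is not contained in the image of $R_O$. As $\bigcap_OR_O=\core_G(H)\le K$, every
factor is seen by some fiber, by Observation~\ref{obs:commutator}. The factors seen by $O$
are composition factors of $R_j/R_O\le\Sym(n/n_j)$, so there are at most $2n/(n_jr_0)$ of
them. Fibers in the same $K$-orbit see the same factors, and there are at most $n_j/r$ such
orbits. Hence $b_0\le2n/(rr_0)$, which is \eqref{eq:nu}.
\end{proof}

\section{Labelings of permutation actions}

We return to the notation of Section~\ref{sec:linear}. Suppose that a finite group $G$ acts
on $\Omega$, preserving types, and write $\phi g$ for the labeling $x\mapsto\phi(gx)$. All
representations in this section are representations of $N$.

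\subsection*{One orbit}

The proof of the next lemma adapts the construction of small-bias sets by Naor and
Naor~\cite{NN}: a large support is first thinned, and then tested by a parity.

\begin{lemma}\label{lem:orbit}
There is an absolute constant $k_0$ such that every transitive $G$-set $X$ has a labeling
$\alpha\colon X\to[k_0]$ with the following properties.
\begin{enumerate}
\item[(a)] If $x\ne y$, then $\Pr_{g\in G}[\alpha(gx)\ne\alpha(gy)]\ge1/4$.
\item[(b)] For every simple group $T$, we have $\delta(T^X)^2\ll\E_{g\in G}\,\delta(\alpha g)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n=|X|$ is bounded, take $\alpha$ injective. Otherwise let $t=\lceil n^{1/4}\rceil$. We
claim that there are $B,R\subseteq X$ with $|R|\le2n^{7/8}$ such that, for $Y\subseteq X$,
\begin{align}
 \Pr_g[\,|gY\cap B|\text{ is odd}\,]&\ge1/4&&\text{if }1\le|Y|\le t,\label{eq:parity}\\
 \Pr_g[\,gY\cap R\ne\emptyset\,]&\ge1/2&&\text{if }|Y|\ge t.\label{eq:hit}
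\end{align}
It suffices to check \eqref{eq:hit} for $|Y|=t$. Put the points independently into $B$ with
probability $1/2$ and into $R$ with probability $n^{-1/8}$. For fixed $Y$, the two left sides
have means $1/2$ and $1-o(1)$. By transitivity, changing one point changes them by at most
$t/n$. By McDiarmid's inequality, each condition fails with probability at most
$\exp(-n/(8t^2))$. There are at most $(n+1)^t$ sets $Y$, and $|R|\le2n^{7/8}$ with probability
at least $1/2$. This proves the claim.

Take $\alpha=(1_B,1_R)$. Part (a) follows from \eqref{eq:parity} for $Y=\{x,y\}$. For (b),
choose $g_0,\ldots,g_8\in G$ and $s\in\{0,\ldots,8\}$ independently and uniformly, and let
\[
 a(x)\defeq1_B(g_0x)\prod_{i=1}^s1_R(g_ix).
\]
Fix a nonempty $Y_0\subseteq X$, and let $Y_i=Y_{i-1}\cap g_i^{-1}R$. By \eqref{eq:hit}, with
probability at least $2^{-8}$ there is no $i\le8$ with $|Y_{i-1}|\ge t$ and $Y_i=\emptyset$.
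Also $\E|Y_8|\le2^8$, so $|Y_8|<t$ with probability $1-o(1)$. Hence, with probability at least
$2^{-9}$, some $Y_i$ has between $1$ and $t$ elements. By \eqref{eq:parity}, the sum
$\sum_{x\in Y_0}a(x)=|g_0Y_s\cap B|$ is odd with probability at least $2^{-9}/36$.

So every nontrivial character of $W=\F_2^X$ equals $-1$ at $a$ with probability bounded below,
and $\delta(u^W)^2\ll\E\|u^av-v\|^2$. Since $u^a\in N[\alpha g_0,\ldots,\alpha g_8]$,
Corollary~\ref{cor:join} bounds this by $C\,\E_g\delta(\alpha g)^2$.
Theorem~\ref{thm:linear} now gives (b).
\end{proof}

\begin{lemma}\label{lem:copies}
Let $X$ and $\alpha$ be as in Lemma~\ref{lem:orbit}, and let $M\le F^X$ be a code. Let
$\Omega=X\times M$, with all points of type $T$ and with $G$ acting on the first coordinate.
Then $\phi(x,m)\defeq(\alpha(x),m_x)$ satisfies $\delta(N)^2\ll\E_g\,\delta(\phi g)^2$.
\end{lemma}

\begin{proof}
Let $p\colon\Omega\to X$ be the projection. Lemma~\ref{lem:orbit}(b), applied to
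$N[p]\cong T^X$, gives $\delta(p)^2\ll\E_g\delta(\phi g)^2$. In a nontrivial irreducible
representation of $N$, there is a fiber $Y=\{x\}\times M$ such that $N_Y$ has no nonzero fixed
vector. The group $N[p,\phi g]$ contains the subgroup of $N_Y$ given by the labeling
$m\mapsto m_{gx}$, and $gx$ is uniform in $X$. By Corollaries~\ref{cor:code}
and~\ref{cor:join},
\[
 \|v\|^2=\delta(N_Y)^2\ll\E_g\,\delta(p,\phi g)^2\ll\E_g\,\delta(\phi g)^2.\qedhere
\]
\end{proof}

\subsection*{From one orbit to all orbits}

\begin{proposition}\label{prop:labeling}
Let $G$ be $d$-generated. Suppose that each subgroup of index $n$ is the stabilizer of at most
$|T|^{2dn}$ points of $\Omega$ of type $T$, for all $n$ and $T$. Then there is a labeling $\phi$,
with at most $|T|^{Cd}$ values on the points of each type $T$, such that
\[
 \delta(N)^2\ll\E_{g\in G}\,\delta(\phi g)^2.
\]
\end{proposition}

\begin{proof}
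Define $\alpha$ on each orbit by Lemma~\ref{lem:orbit}. Let $\Omega_k$ be the $G$-invariant set
of points whose stabilizers have level $k$ in the sense of Theorem~\ref{thm:levels}.

\emph{Step 1: one level.}
Let $X_i$ be the orbits in $\Omega_k$, with sizes $n_i$ and types $T_i$. Denote
$N_i=T_i^{X_i}$ and $z_i=|N_i|^{C_1d}$. By Theorem~\ref{thm:levels}(a), for a large absolute
constant $C_1$,
\[
 \sum_i\frac1{z_i}\le\sum_T\sum_{n\ge1}C^{dn}|T|^{(2-C_1)dn}\le1.
\]
For each type $T$ in $\Omega$, let $F_T$ be the smallest $\F_2$-space with
$|F_T|\ge|T|^{104C_1d}$. It does not depend on $k$. By Fact~\ref{fact:code}, there are codes
$M_i\le F_{T_i}^{X_i}$ with $|M_i|\ge z_i^{52}$. Let $\Lambda=\prod_TT^{[k_0]\times F_T}$ and
$J=G\times\Lambda$. For $m\in M_i$, define $\theta_{i,m}$ on the free generators
$(g,\lambda)\in J$ by
\[
 \theta_{i,m}(g,\lambda)\defeq\bigl(\lambda_{T_i}(\alpha(gx),m_{gx})\bigr)_{x\in X_i}\in N_i.
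\]
For fixed $g$ and uniform $\lambda$, the element $(\theta_{i,m}(g,\lambda))_{m\in M_i}$ is
uniform in the subgroup of $N_i^{M_i}$ given by the translate by $g$ of the labeling in
Lemma~\ref{lem:copies}. By that lemma and \eqref{eq:delta}, the gap of $(\theta_{i,m})_m$ is at
least an absolute constant. Let $m^i\in M_i$ be given by Theorem~\ref{thm:sampling}, and set
$\phi(x)\defeq(\alpha(x),m^i_x)$ for $x\in X_i$. By \eqref{eq:delta} again, the conclusion of
Theorem~\ref{thm:sampling} reads
\begin{equation}\label{eq:level}
 \delta(N_Y)^2\ll\E_{g}\,\delta(N_Y[\phi g])^2
\end{equation}
for $Y=\Omega_k$. The same inequality follows for every $Y\subseteq\Omega_k$, by pulling back
representations along the projection $N_{\Omega_k}\to N_Y$. Doing this for every $k$ defines
$\phi$ on $\Omega$, with values in $[k_0]\times F_T$ on the points of type $T$.

\emph{Step 2: separating the levels.}
Fix a nontrivial irreducible representation of $N$. Choose $x_0\in\Omega_k$ whose factor acts
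nontrivially, with $k$ maximal. The factors of higher level act trivially, so we may delete those
points from $\Omega$. If $k=0$, we are done by \eqref{eq:level}. Otherwise, by
Theorem~\ref{thm:levels}(b), some $h\in G$ moves $x_0$ and fixes all points of level less than
$k$. For $g\in G$, denote
\[
 Y_g\defeq\{x\in\Omega:\alpha(gx)\ne\alpha(ghx)\}\subseteq\Omega_k.
\]
This set is a union of fibers of $(\phi g,\phi gh)$. Hence
$N_{Y_g}[\phi g']\le N[\phi g,\phi gh,\phi g']$ for all $g'\in G$. By \eqref{eq:level} and
Corollary~\ref{cor:join},
\[
 \delta(N_{Y_g})^2\ll\delta(\phi g)^2+\delta(\phi gh)^2+\E_{g'}\,\delta(\phi g')^2.
\]
By Lemma~\ref{lem:orbit}(a), we have $x_0\in Y_g$ for at least a quarter of all $g$, and for these
$\delta(N_{Y_g})=\|v\|$. Averaging over $g$ proves the proposition.
\end{proof}

\section{Proofs of the main theorems}

The following lemma is needed only for the layer and for Corollary~\ref{cor:criterion}.

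\begin{lemma}\label{lem:abelian}
Let $A\lhd G$ be abelian, and let $S$ be a multiset in $G$ whose image in $G/A$ has gap at least
$1/2$. Let $V$ be an irreducible representation of $G$ whose $A$-isotypic components $V_\chi$ have
dimension at least $2$. Then $\En_S(v)\ge\|v\|^2/8$ for all $v\in V$.
\end{lemma}

\begin{proof}
Give $\bigoplus_\chi\End(V_\chi)$ the Hilbert--Schmidt norm and the conjugation action, which
factors through $G/A$. Denote $\Phi(v)\defeq\bigoplus_\chi v_\chi v_\chi^*/\|v_\chi\|$, with the
term $0$ when $v_\chi=0$. This map is equivariant and preserves norms. It is $\sqrt2$-Lipschitz,
because
\[
 \|x\|^2+\|y\|^2-2\frac{|\langle x,y\rangle|^2}{\|x\|\|y\|}\le2\|x-y\|^2.
\]
Let $\|v\|=1$. The fixed operators are the scalars. By Cauchy--Schwarz, the projection of $\Phi(v)$
onto them has squared norm $(\sum_\chi\|v_\chi\|)^2/\dim V\le1/2$. Hence
$2\En_S(v)\ge\En_S(\Phi(v))\ge1/4$.
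\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first inequality is clear. Let $N\lhd G$ be semisimple and let $d=d(G)$. Identify $N$ with
$N_\Omega$, where $\Omega$ is its set of simple factors, on which $G/N$ acts by conjugation.

A subgroup $H\le G$ of index $n$ is generated by $dn$ elements. A factor of type $T$ with
stabilizer $H$ gives a homomorphism $H\to\Aut(T)$, whose restriction to $N$ determines the factor.
As $|\Aut(T)|\le|T|^2$, there are at most $|T|^{2dn}$ such factors. So
Proposition~\ref{prop:labeling} provides a labeling $\phi$. By Proposition~\ref{prop:semisimple},
the group $N[\phi]$ has a multiset $S_1$ with $|S_1|\ll d$ and gap at least $1/2$.

Choose the $u_T$ by Fact~\ref{fact:involution}(b), and let $u=(u_{T_x})_x\in N$. Every
$G$-conjugate of $u$ is an $N$-conjugate, so $G=NC_G(u)$. Choose a multiset $S_2$ in $C_G(u)$, of
size $e(G/N)$, whose image in $G/N$ has gap at least $1/2$. Let $v$ be a vector in a representation
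$V$ of $G$, and denote $\eta^2\defeq\En_{S_1}(v)+\En_{S_2}(v)$. Then
$\delta(\Delta)\le\delta(\phi)\ll\eta$. We show that $\delta(G)\ll\eta$.

Decompose $V=\bigoplus_\chi V_\chi$ over all characters of $\F_2^\Omega$, acting through
$a\mapsto u^a$, and let $\xi(\chi)\defeq\|v_\chi\|$. The group $G/N$ permutes the characters, so $\xi$
is a vector in a permutation representation of $G/N$. For $s\in C_G(u)$ we have
$s^{-1}u^as=u^{a\circ s}$, so $sV_\chi=V_{s\chi}$. By the triangle inequality in each component,
$\|s\xi-\xi\|\le\|sv-v\|$. Hence $\En_{S_2}(\xi)\le\eta^2$, and therefore $\|g\xi-\xi\|\ll\eta$ for
\emph{every} $g\in G$. Since
\[
 \|u^av-v\|=2\Bigl(\sum_{\chi(a)=-1}\xi(\chi)^2\Bigr)^{1/2},
\]
it follows that
\[
 \|u^{a\circ g}v-v\|\le\|u^av-v\|+C\eta\qquad(a\in\F_2^\Omega,\ g\in G).
\]
For $a\in W(\phi)$ the right side is $O(\eta)$, and $a\circ g$ runs over $W(\phi g)$. By
Theorem~\ref{thm:linear}, we have $\delta(\phi g)\ll\eta$ for every $g$. By
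Proposition~\ref{prop:labeling}, we get $\delta(N)\ll\eta$.

The vector $P_Nv$ lies in a representation of $G/N$, and $\En_{S_2}(P_Nv)\le\eta^2$. So
$\|P_Nv-P_Gv\|\ll\eta$, and thus $\delta(G)\ll\eta$. Repeat the smaller of $S_1$ and $S_2$ until
their sizes are within a factor of two. The union has size $O(d+e(G/N))$ and gap at least an
absolute constant. Lemma~\ref{lem:boost} finishes the semisimple case.

Now let $N$ be the layer, with center $A$. Then $N/A$ is a semisimple normal subgroup of $G/A$, so
it suffices to show $e(G)\ll e(G/A)$. Consider an irreducible representation of $G$ that is
nontrivial on $A$. Its $A$-isotypic components are nontrivial representations of the perfect group
$N$, so they have dimension at least $2$. By Lemma~\ref{lem:abelian}, any lift of an optimal
multiset of $G/A$ has gap at least $1/8$ in $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
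All factors of a series of length $\ell$ are semisimple. Apply Theorem~\ref{thm:main} to each of
them, using that $d$ does not increase in quotients.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:profinite}]
A finite subset with a spectral gap generates every finite continuous quotient. Conversely, let the
product $K$ be topologically $d$-generated, and let $K_n$ be the product of its first $n$ factors.
The sequence $e(K_n)$ is nondecreasing, and it is $O(d)$ by Theorem~\ref{thm:main}. So it is
eventually equal to some $k$. The sets of $k$-tuples in $K$ whose image in $K_n$ has gap at least
$1/2$ are closed, nonempty and decreasing. A tuple in their intersection has a spectral gap, since
the functions that factor through some $K_n$ are dense in $L^2(K)$. Finally, a product of pairwise
nonisomorphic simple groups is topologically $2$-generated.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:criterion}]
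The conditions are clearly necessary, and they pass to quotients. For sufficiency we use induction
on the length. Let $A$ be the last nontrivial term of the series, so that $e(G/A)$ is bounded. If
$A$ is semisimple, apply Theorem~\ref{thm:main}. If $A$ is abelian, add a lift of an optimal multiset
of $G/A$ to the given multiset. By Lemma~\ref{lem:abelian}, the lift has gap at least $1/8$ in every
irreducible representation that is not of abelian type.
\end{proof}

The last remark explains the bound on the length. Its argument adapts to finite groups the repeated
thinning and superposition of sets used by Hutchcroft and Pete~\cite{HP}. A related iteration for
$p$-groups is due to Lackenby~\cite{Lac}.

\begin{remark}[Dependence on the length]\label{rem:length}
The factor $C^\ell$ in Theorem~\ref{thm:length} cannot be replaced by $o(\ell)$. Let $R_0$ be free of
rank $2$, and let $R_{j+1}$ be the intersection of the kernels of all surjections $R_j\to\Alt(5)$.
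Denote $Q_j=R_0/R_j$. The group $R_j$ is free of rank $|Q_j|+1$. By Hall's theorem~\cite{Hall},
$R_j/R_{j+1}$ is the largest power of $\Alt(5)$ with this many generators, and it is not generated by
fewer. We show that $k\defeq e(Q_\ell)$ satisfies $\ell\ll k$.

Let $S$ be an optimal multiset, and let $t=1/(2k)$. For a nonempty $U\subseteq Q_j$, denote
$h(U)=\E_{s\in S}|sU\setminus U|/|U|$. If $U$ has density at most $t$, the gap gives $h(U)\ge1/4$. From
such a $U$, with $j<\ell$, we construct a set of density at most $t$ in $Q_{j+1}$ for which $h$ is
smaller by a factor $1+t/6$. We can start from a singleton in $Q_j$ with
$j=\lceil\log_2(1/t)\rceil$, so this proves $t\ell\ll1$.

Passing to a component, assume that $U$ is connected in the Cayley graph. It spans at most
$k|U|<|Q_j|$ edges, so its loops generate a proper subgroup of $R_j/R_{j+1}$. A component $U'$ of its
preimage in $Q_{j+1}$ therefore has density $\mu\le t/2$, and $h(U')=h(U)$. Take the union of
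$m=\lfloor t/\mu\rfloor\ge2$ independent random right translates of $U'$. Its density is at most $t$,
and the ratio of its expected boundary to its expected size is at most
\[
 h(U)\,\frac{m\mu(1-\mu)^{m-1}}{1-(1-\mu)^m}
 \le\frac{h(U)}{1+(m-1)\mu/2}\le\frac{h(U)}{1+t/6}.
\]
Some choice of the translates gives the required set.
\end{remark}

\section*{Glossary of Notation}
\addcontentsline{toc}{section}{Glossary of Notation}

{\small
\begin{tabular}{@{}l@{\quad}p{0.72\textwidth}@{}}
$d(G),\ e(G)$ & least number of generators, and of generators with gap at least $1/2$\\
$\En_S(v),\ \gap_G(S)$ & quadratic form and normalized gap of $S$, \eqref{eq:gap}\\
$\delta(H)$ & distance from $v$ to the $H$-fixed vectors\\
$\Omega,\ T_x,\ N_Y$ & set of simple factors, type of $x$, product of the factors in $Y$\\
$N[\phi],\ \delta(\phi),\ \Delta$ & subgroup given by a labeling, $\delta(N[\phi])$, and the diagonal\\
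$u^a,\ u^W,\ W(\phi)$ & see Section~\ref{sec:linear}\\
$\phi g$ & the labeling $x\mapsto\phi(gx)$
\end{tabular}}

\end{document}
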